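\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[centering,text={15cm,23cm}]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{examples}[theorem]{Examples}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\fos}{\mathfrak{s}}
\newcommand{\shC}{\mathcal{C}}
\newcommand{\shD}{\mathcal{D}}
\newcommand{\shG}{\mathcal{G}}
\newcommand{\shK}{\mathcal{K}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SO}{\operatorname{SO}}
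\newcommand{\PL}{\operatorname{PL}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\lra}{\longrightarrow}

\begin{document}

\title{Wild automorphisms of the tropical torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for $n\ge5$ the group of integral piecewise linear
automorphisms of $\RR^n$ is not generated by linear maps and mutations.
The obstruction comes from smooth four-dimensional topology. For $n=5$
we construct a homomorphism onto the smooth mapping class group of the
four-sphere that kills all mutations. An exotic diffeomorphism of $S^4$,
as recently found by Kang, Park and Taniguchi, then gives a wild
automorphism, and it stays wild after adding any number of variables.

The same construction shows that Thurston's group of piecewise integral
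projective homeomorphisms of $S^m$, for any $m\ge4$, can be finitely
generated only if $\pi_0\Diff(S^4)$ is.
\end{abstract}

\maketitle
\tableofcontents

%===========================================================
\section*{Introduction}

The divisorial valuations on an algebraic torus along which the form
$\Omega=d\log x_1\wedge\dots\wedge d\log x_n$ has a pole are labelled
by the primitive vectors of $\ZZ^n$. A birational map that preserves
$\Omega$ up to sign permutes these valuations piecewise linearly. It
thus has a tropicalization in the group $G_n$ of homeomorphisms of
$\RR^n$ that are given by an element of $\GL_n(\ZZ)$ on each cone of
some complete rational fan. The basic non-linear examples are the
\emph{mutations}
\begin{equation}\label{Eq: mutation}
(x',x_n)\longmapsto \big(x',\,x_n+h(x')\big),
\end{equation}
where $h:\RR^{n-1}\to\RR$ is integral linear on the cones of a rational
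fan. They are the tropicalizations of the wall crossing transformations
from which cluster varieties are glued \cite{GHK}. Let
$T_n\subseteq G_n$ be the subgroup generated by $\GL_n(\ZZ)$ and all
mutations. Its elements are called \emph{tame}, and the remaining
elements of $G_n$ are called \emph{wild}. The tame generators problem
for the tropical torus asks whether $T_n=G_n$.

In dimension two the answer is yes. The orientation preserving part of
$G_2$ is Thompson's group $T$, which is generated by $\SL_2(\ZZ)$ and
one mutation \cite{Us}, and Blanc proved the corresponding statement for
birational maps \cite{Bl}. In higher dimensions there is a Sarkisov
program for volume preserving maps \cite{CK}, but its links need not be
mutations. The groups $G_n$ also occur in other settings. They are the
automorphism groups of the free abelian lattice-ordered groups
\cite{Be}, and they consist of the homogeneous tropical rational
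automorphisms, cf.\ \cite{GR}. Acting on the sphere of rays, $G_n$ is
Thurston's group of piecewise integral projective homeomorphisms of
$S^{n-1}$, cf.\ \cite{CFP}, \S7. A question attributed to Thurston asks
whether these groups are finitely generated.

We answer the tame generators problem in the negative in every dimension
$n\ge5$, and we relate Thurston's question to an open problem on smooth
four-manifolds.

\begin{theorem}\label{Thm: Main}
\begin{enumerate}
\item[(a)]
There is a surjective homomorphism $\theta:G_5\to\pi_0\Diff(S^4)$ that
sends every mutation to the identity.
\item[(b)]
There exists $g\in G_5$ such that $g\times\id_{\RR^{n-5}}$ is wild for
every $n\ge5$. For $n\ge6$ the index of $T_n$ in $G_n$ is infinite.
\item[(c)]
Suppose that for some $n\ge5$ the group $G_n$ is generated by $T_n$ and
finitely many further elements. Then $\pi_0\Diff(S^4)$ is finitely
generated.
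\end{enumerate}
\end{theorem}

Part (b) contrasts with the polynomial case, where Nagata's automorphism
is wild \cite{SU} but becomes tame after adding a variable \cite{Smi}.
To deduce (b) from (a) we use the following theorem, which at present is
available as a preprint. Parts (a) and (c) do not depend on it.

\begin{theorem}[Kang, Park and Taniguchi; \cite{KPT}, Theorem 1.1]
\label{Thm: KPT}
The standard four-sphere has an orientation preserving diffeomorphism
that is not smoothly isotopic to the identity.
\end{theorem}

Let us describe the construction. An element of $G_5$ pulls back the
standard smooth structure of $\RR^5\setminus\{0\}$ to another one. Near
each cone of a suitable fan, both structures are invariant under
dilations and under translations along the cone. We call smooth
structures with this property \emph{regular}. The spheres normal to the
non-zero cones have dimension at most three. The theorems of Smale and
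Hatcher therefore imply that any two regular structures are joined by a
path, and that every loop of regular structures can be filled in.
Transport along such a path turns an element of $G_5$ into a
diffeomorphism, well-defined up to isotopy. This is the homomorphism
$\theta$. It is constructed in \S\ref{Sect: Smoothings}, after some
preparations in \S\ref{Sect: PL}.

Surjectivity is proved in \S\ref{Sect: Realization}. We replace a
diffeomorphism by its linear interpolation on a fine triangulation, and
check by an averaging argument that $\theta$ recovers the
diffeomorphism. A sequence of star subdivisions then makes all linear
pieces unimodular without changing $\theta$. In \S\ref{Sect: Higher} we
pass to higher dimensions by observing that the derivative of a tame map
normal to a ray is again tame. We also give a consequence for toric
pairs.

Smoothing a triangulated manifold by induction over links is classical,
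see \cite{Mu} and \cite{Th}, \S3.10. The approximation of smooth maps by
secant maps is due to Whitehead \cite{Wh}. The idea that spaces of
simplexwise linear homeomorphisms reflect diffeomorphism groups goes
back to Cairns, Thom and Kuiper, see \cite{Ku} and \cite{BCH}. The
closest earlier work on the algebraic side that we know of is Nariman's
proof that the identity component of the group of PL homeomorphisms of a
surface is simple \cite{Na}.

We do not decide Thurston's question, since we do not know whether
$\pi_0\Diff(S^4)$ is finitely generated. We do not treat tameness for
$n=3,4$, where our obstruction vanishes. We also leave open whether a
wild element can be the tropicalization of some volume preserving
birational map.

%===========================================================
\section{The piecewise linear geometry}
\label{Sect: PL}

\subsection{Fans and tangent maps}

Let $V=\RR^n$. By a \emph{fan} we mean a finite complete fan $\Sigma$ of
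strictly convex polyhedral cones in $V$, not necessarily rational. For
$\sigma\in\Sigma$ write $L_\sigma$ for its linear span, $\Int\sigma$ for
its relative interior and
\[
U_\sigma=\bigcup_{\tau\supseteq\sigma}\Int\tau
\]
for its open star. For $\sigma\subseteq\tau$ put
$W_{\sigma,\tau}=U_\tau+L_\sigma$. This is the preimage of the open star
of the image of $\tau$ in the quotient fan in $V/L_\sigma$. Hence for
$\tau,\tau'\supseteq\sigma$,
\begin{equation}\label{Eq: stars}
U_\tau\cap U_{\tau'}=U_\omega,\qquad
W_{\sigma,\tau}\cap W_{\sigma,\tau'}=W_{\sigma,\omega},
\end{equation}
where $\omega$ is the smallest cone containing $\tau$ and $\tau'$. Both
intersections are empty if there is no such cone. The sets
$W_{\sigma,\tau}$ with $\dim\tau=\dim\sigma+1$ cover
$V\setminus L_\sigma$.

Denote by $\PL_n$ the group of homeomorphisms of $V$ that are linear on
the cones of some fan. It contains $G_n$.

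\begin{construction}\label{Constr: tangent map}
\emph{(Tangent maps.)}
Let $g\in\PL_n$ be linear on the cones of $\Sigma$, and let
$v\in\Int\sigma$. The \emph{tangent map} of $g$ at $v$ is
\[
D_vg(x)=g(x+Rv)-g(Rv),\qquad R\gg0.
\]
For each maximal cone $\tau\supseteq\sigma$ it agrees on $\tau+L_\sigma$
with the linear extension of $g|_\tau$. Thus it depends only on
$\sigma$, and we also write $g_\sigma$ for it. The definition gives the
chain rule
\begin{equation}\label{Eq: chain rule}
D_v(g\circ g')=D_{g'(v)}g\circ D_vg'.
\end{equation}
In particular $g_\sigma\in\PL_n$. Let $a_\sigma\in\GL(V)$ agree with $g$
on some maximal cone containing $\sigma$. Then
\begin{equation}\label{Eq: tangent map}
g_\sigma|_{U_\sigma}=g|_{U_\sigma},\qquad
g_\sigma(x+w)=g_\sigma(x)+a_\sigma w\quad\text{for }w\in L_\sigma.
\end{equation}
\end{construction}

\subsection{Linear isotopies}

\begin{definition}
A \emph{linear isotopy} is a family $g_t\in\PL_n$, $t\in[0,1]$, of maps
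that are linear on the cones of one fixed fan, with matrices depending
smoothly on $t$.
\end{definition}

\begin{examples}\label{Expl: isotopies}
1)\ Replacing $h$ by $th$ in \eqref{Eq: mutation} gives a linear isotopy
from the identity to any mutation.\\[1ex]
2)\ Every element of $\GL_n(\RR)$ is linearly isotopic to the identity
or to a fixed reflection.
\end{examples}

Integrality imposes no restriction up to linear isotopy.

\begin{proposition}\label{Prop: unimodular}
Every $g\in\PL_n$ that is linear on the cones of a rational fan is
joined to an element of $G_n$ by a finite sequence of linear isotopies.
\end{proposition}

\begin{proof}
Every rational fan becomes unimodular after finitely many star
subdivisions at primitive lattice vectors (\cite{CLS}, Theorem~11.1.9).
So we may assume $g$ is linear on the cones of a unimodular fan
$\Sigma$. Since $g$ is bi-Lipschitz, a small change of its values on the
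primitive ray generators is a linear isotopy. We may therefore assume
that the simplicial fan $g\Sigma$ is rational. Rescaling these values by
positive factors is also a linear isotopy. We thus arrive at the
following situation:
\begin{itemize}
\item[$(*)$]
$\Sigma$ is unimodular, $g$ is linear on its cones, and $g$ maps the
primitive ray generators of $\Sigma$ to those of $g\Sigma$.
\end{itemize}

Let $w$ be a primitive vector in $\Int g(\sigma)$, where
$\sigma\in\Sigma$ has primitive generators $v_1,\dots,v_d$ and $d\ge2$.
The star subdivision $\Sigma'$ of $\Sigma$ at $v=v_1+\dots+v_d$ is
unimodular. Let $g_t$ be linear on the cones of $\Sigma'$, agree with
$g$ on the old rays, and satisfy
\[
g_t(v)=(1-t)g(v)+tw.
\]
This vector lies in $\Int g(\sigma)$. Hence $g_t$ is a homeomorphism,
mapping $\Sigma'$ onto the star subdivision of $g\Sigma$ at $g_t(v)$.
The pair $(\Sigma',g_1)$ again satisfies $(*)$.

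In this way we can carry out any sequence of star subdivisions of
$g\Sigma$ at primitive vectors. After finitely many steps $g\Sigma$ is
unimodular, and then $(*)$ implies $g\in G_n$.
\end{proof}

%===========================================================
\section{Regular smooth structures}
\label{Sect: Smoothings}

\subsection{Atlases adapted to a fan}

Fix a fan $\Sigma$ in $V$. For $\sigma\in\Sigma$ let $A_\sigma$ be the
contractible Lie group of maps $x\mapsto rx+w$ with $r>0$ and
$w\in L_\sigma$. It acts freely and properly on $V\setminus L_\sigma$,
with quotient the sphere of rays in $V/L_\sigma$. Let $\shG_\sigma$ be
the group of orientation preserving homeomorphisms of $V$ commuting with
$A_\sigma$. Its elements fix $L_\sigma$ pointwise, and
$\shG_\tau\subseteq\shG_\sigma$ for $\sigma\subseteq\tau$. The linear
elements of $\shG_\sigma$ form a connected Lie group $B_\sigma$.

\begin{definition}\label{Def: atlas}
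Let $P$ be a smooth manifold. A \emph{$\Sigma$-atlas over $P$} consists
of homeomorphisms
\[
\Phi_\sigma:P\times V\lra P\times V,\qquad
(p,x)\longmapsto\big(p,\Phi_{\sigma,p}(x)\big),\qquad
\Phi_{\sigma,p}\in\shG_\sigma,
\]
one for each non-zero $\sigma\in\Sigma$. For $\sigma\subseteq\tau$ we
require $\Phi_\sigma\circ\Phi_\tau^{-1}$ to restrict to a diffeomorphism
$\Phi_\tau(P\times U_\tau)\to\Phi_\sigma(P\times U_\tau)$.
\end{definition}

By \eqref{Eq: stars} the maps $\Phi_\sigma|_{P\times U_\sigma}$ are the
charts of a smooth structure on $P\times(V\setminus\{0\})$. A smooth
structure arising in this way, for some fan, is called \emph{regular}.
The action of $\RR_{>0}$ on $P\times(V\setminus\{0\})$ is smooth, free
and proper. The quotient is therefore a smooth manifold with a proper
submersion to $P$. By Ehresmann's theorem it is a smooth fibre bundle,
which we call the \emph{sphere bundle} of the structure.

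If $P$ is a point we denote regular structures by $\fos$, and the
resulting closed manifold by $S_\fos$. The atlas with all
$\Phi_\sigma=\id$ defines the standard structure $\fos_0$, and
$S_{\fos_0}$ is the standard sphere $S^{n-1}$.

\begin{remark}\label{Rem: atlases}
1)\ Atlases pull back under smooth maps $P'\to P$.\\[1ex]
2)\ If $\Sigma'$ refines $\Sigma$, a $\Sigma$-atlas yields a
$\Sigma'$-atlas for the same smooth structure. One sets
$\Phi_{\sigma'}=\Phi_\sigma$ with $\sigma$ the smallest cone containing
$\sigma'$, noting that $U_{\sigma'}\subseteq U_\sigma$ and
$\shG_\sigma\subseteq\shG_{\sigma'}$. Thus finitely many regular
structures can always be described with one fan.\\[1ex]
3)\ Two $\Sigma$-atlases $\Phi$, $\Phi'$ define the same smooth
structure if and only if $\Phi'_\sigma=b_\sigma\circ\Phi_\sigma$ for
smooth maps $b_\sigma:P\to B_\sigma$. Indeed, if the structures agree
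then $\Phi'_\sigma\circ\Phi_\sigma^{-1}$ is smooth near
$P\times\Int\sigma$. By translation it is smooth near $P\times\{0\}$. A
positively homogeneous map that is differentiable at the origin is
linear. The converse is clear.\\[1ex]
4)\ The pull-back of a regular structure by $g\in\PL_n$ is regular. In
fact, choose $\Sigma$ such that $g$ is linear on its cones and the
structure is given by a $g\Sigma$-atlas $\Phi'$. By
\eqref{Eq: tangent map} the maps
$a_\sigma^{-1}\circ\Phi'_{g\sigma}\circ g_\sigma$ form a $\Sigma$-atlas
for the pull-back. In particular $g$ induces a diffeomorphism
$\bar g:S_{g^*\fos}\to S_\fos$.
\end{remark}

\subsection{Extension of families}

We use two classical facts on spheres of dimension $j\le3$. First, a
smooth manifold homeomorphic to $S^j$ is diffeomorphic to $S^j$
\cite{Mo}, \cite{Mu}. Second, the inclusion of $\SO(j+1)$ into the group
$\Diff^+(S^j)$ of orientation preserving diffeomorphisms is a homotopy
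equivalence. This is elementary for $j\le1$, and is due to Smale
\cite{Sma} for $j=2$ and to Hatcher \cite{Ha} for $j=3$.

\begin{proposition}\label{Prop: extension}
Let $n\le5$ and $m\in\{1,2\}$. Suppose given a $\Sigma$-atlas over the
complement of a closed ball in $\RR^m$. Then there is a $\Sigma$-atlas
over $\RR^m$ that defines the same smooth structure over the complement
of some larger ball.
\end{proposition}

\begin{proof}
We construct the $\Phi_\sigma$ by induction on $k=n-\dim\sigma$. Since
$\sigma\neq0$ we have $k\le4$. At each step we may enlarge the ball, and
by Remark~\ref{Rem: atlases},3 we may compose the given chart with a
smooth map to $B_\sigma$. For $k=0$ the group $\shG_\sigma$ is trivial
and there is nothing to do.

Let $k\ge1$, and assume compatible charts $\Phi_\tau$ over $\RR^m$ have
been found for all cones of larger dimension than $\sigma$. For
$\tau\supsetneq\sigma$ they commute with $A_\sigma$. By
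\eqref{Eq: stars} their restrictions to $\RR^m\times W_{\sigma,\tau}$
thus define a smooth structure on $\RR^m\times(V\setminus L_\sigma)$.
Denote this manifold by $E$, and write $E_0$ for the same set with its
standard smooth structure. The group $A_\sigma$ acts smoothly on $E$.

Choose a complement to $L_\sigma$ with a Euclidean norm, and let
$S^{k-1}$ be its unit sphere. Points of $V\setminus L_\sigma$ are then
uniquely of the form $w+ru$ with $w\in L_\sigma$, $r>0$ and
$u\in S^{k-1}$. An $A_\sigma$-equivariant diffeomorphism $\Psi:E\to E_0$
over $\RR^m$ satisfies
\[
\Psi_p(w+ru)=w+r\Psi_p(u).
\]
By compactness of $S^{k-1}$, both $\Psi$ and $\Psi^{-1}$ extend
continuously by the identity on $\RR^m\times L_\sigma$. Hence choosing
$\Phi_\sigma$ compatibly with all $\Phi_\tau$, $\tau\supsetneq\sigma$,
is the same as choosing an orientation preserving, equivariant
diffeomorphism $E\to E_0$ over $\RR^m$.

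Such a diffeomorphism exists. Indeed, $E/A_\sigma\to\RR^m$ is a proper
submersion with fibres homeomorphic to $S^{k-1}$. Since $k-1\le3$, it is
smoothly isomorphic to $\RR^m\times S^{k-1}$. The principal bundle
$E\to E/A_\sigma$ is trivial because $A_\sigma$ is contractible. This
gives an equivariant diffeomorphism $\Psi:E\to E_0$. After composing
with a reflection fixing $L_\sigma$ if necessary, it preserves
orientation.

It remains to match $\Psi$ with the given chart $\Phi^{\rm old}_\sigma$.
Over the complement $P_0$ of a large ball,
$\gamma=\Phi_\sigma^{\rm old}\circ\Psi^{-1}$ is a smooth family in the
group
\[
\shD\simeq C^\infty(S^{k-1},A_\sigma)\rtimes\Diff^+(S^{k-1})
\]
of orientation preserving, equivariant diffeomorphisms of
$V\setminus L_\sigma$. The first factor is contractible and $k-1\le3$,
so $\SO(k)\to\shD$ is a homotopy equivalence. There is hence a smooth
map $b:P_0\to\SO(k)\subseteq B_\sigma$ such that $b\gamma$ is
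null-homotopic. The restriction of $b\gamma$ to the complement of a
larger ball then extends to a smooth family $\tilde\gamma$ over $\RR^m$.
Put $\Phi_\sigma=\tilde\gamma\circ\Psi$.
\end{proof}

\subsection{Construction of $\theta$}

Assume $n\le5$ in this subsection. A \emph{path} from $\fos$ to $\fos'$
is a regular structure over $\RR$ that is the product with $\fos$ for
$t\ll0$ and the product with $\fos'$ for $t\gg0$. Lift $\partial_t$ to a
vector field on the sphere bundle, taking the product lift for $|t|$
large. Its flow defines a diffeomorphism $S_\fos\to S_{\fos'}$. The
lifts form a convex set, so the isotopy class of this diffeomorphism
depends only on the path. We call it the \emph{transport} along the
path.

\begin{lemma}\label{Lem: transport}
Any two regular structures $\fos,\fos'$ are joined by a path, and the
transport $\tr(\fos,\fos')$ does not depend on the path. Moreover, as
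isotopy classes,
\begin{align}
\tr(\fos',\fos'')\circ\tr(\fos,\fos')&=\tr(\fos,\fos''),
\label{Eq: composition}\\
\bar g\circ\tr(g^*\fos,g^*\fos')&=\tr(\fos,\fos')\circ\bar g
\qquad\text{for }g\in\PL_n.
\label{Eq: equivariance}
\end{align}
\end{lemma}

\begin{proof}
Existence is Proposition~\ref{Prop: extension} for $m=1$. By
Remark~\ref{Rem: atlases},2 and 3 and the connectedness of $B_\sigma$,
the atlas of a path can be chosen to agree, for $|t|$ large, with
prescribed atlases of its end points. Thus paths can be concatenated.

Given two paths from $\fos$ to $\fos'$, concatenate the first with the
reverse of the second to obtain an atlas over $S^1$. The monodromy of
its sphere bundle is the first transport followed by the inverse of the
second. Pull this atlas back to the complement of a disc in $\RR^2$ by
radial projection, and apply Proposition~\ref{Prop: extension} with
$m=2$. We see that the sphere bundle over a large circle extends to
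$\RR^2$. It is therefore trivial, and the two transports agree.

Finally, \eqref{Eq: composition} follows by concatenation, and
\eqref{Eq: equivariance} follows by pulling back a path by $g$.
\end{proof}

\begin{definition}\label{Def: theta}
For $g\in\PL_n$ define
\[
\theta(g)=\bar g\circ\tr(\fos_0,g^*\fos_0)\in\pi_0\Diff(S^{n-1}).
\]
\end{definition}

\begin{proposition}\label{Prop: theta}
The map $\theta$ is a homomorphism, and it is constant along linear
isotopies. For $a\in\GL_n(\RR)$, $\theta(a)$ is the class of $\bar a$.
In particular, $\theta$ kills all mutations, and $\theta(T_n)$ consists
of the identity and the class of a reflection.
\end{proposition}

\begin{proof}
For $g,h\in\PL_n$, equations \eqref{Eq: composition} and
\eqref{Eq: equivariance} give
\begin{align*}
\theta(gh)
&=\bar g\circ\bar h\circ\tr(h^*\fos_0,h^*g^*\fos_0)
  \circ\tr(\fos_0,h^*\fos_0)\\
&=\bar g\circ\tr(\fos_0,g^*\fos_0)\circ\bar h\circ\tr(\fos_0,h^*\fos_0)
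=\theta(g)\theta(h).
\end{align*}

Let $g_t$ be a linear isotopy. Reparametrize it to be defined on $\RR$
and constant for $t\le0$ and for $t\ge1$. Use one fixed maximal cone for
each $\sigma$ to define the linear maps $a_{\sigma,t}$ of
Construction~\ref{Constr: tangent map}. By \eqref{Eq: tangent map} the
maps $a_{\sigma,t}^{-1}\circ(g_t)_\sigma$ form an atlas over $\RR$, with
transition maps $a_{\sigma,t}^{-1}a_{\tau,t}$. This is a path from
$g_0^*\fos_0$ to $g_1^*\fos_0$, and $(t,x)\mapsto(t,g_t(x))$ trivializes
its sphere bundle. Hence
$\tr(g_0^*\fos_0,g_1^*\fos_0)=\bar g_1^{-1}\circ\bar g_0$, and
\eqref{Eq: composition} yields $\theta(g_0)=\theta(g_1)$.

For linear $a$ we have $a^*\fos_0=\fos_0$, so $\theta(a)$ is the class
of $\bar a$. The last statement follows from
Examples~\ref{Expl: isotopies}.
\end{proof}

%===========================================================
\section{Realizing diffeomorphisms}
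\label{Sect: Realization}

Throughout this section $n=5$. Our goal is the following.

\begin{theorem}\label{Thm: surjective}
$\theta(G_5)=\pi_0\Diff(S^4)$.
\end{theorem}

Identify $\RR^4$ with an open hemisphere of $S^4$ by sending $y$ to the
ray through $(y,1)$. Every orientation preserving diffeomorphism of
$S^4$ is isotopic to one supported in a prescribed disc. Since
reflections lie in the image, it suffices to realize the class of a
diffeomorphism $f$ of $\RR^4$ with compact support in $(-1,1)^4$. Fix
such an $f$.

For a positive integer $N$ put $f_N(y)=Nf(y/N)$. This defines the same
class in $\pi_0\Diff(S^4)$ as $f$. In what follows $C$ denotes a
constant that may change from line to line but is independent of $N$,
and $N$ is taken sufficiently large. We have
\begin{equation}\label{Eq: bounds}
\|Df_N\|\le C,\qquad\|(Df_N)^{-1}\|\le C,\qquad\|D^2f_N\|\le C/N.
\end{equation}
We repeatedly use that $\id+u$ is an orientation preserving bi-Lipschitz
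homeomorphism of $\RR^4$ whenever the Lipschitz constant $\Lip(u)$ is
less than $1$.

\subsection{The secant map}

Let $\shK$ be the $\ZZ^4$-periodic triangulation of $\RR^4$ cut out by
the hyperplanes $y_i\in\ZZ$ and $y_i-y_j\in\ZZ$. Let $g$ be the map that
is affine on each simplex of $\shK$ and agrees with $f_N$ on the
vertices. It is the identity outside the cube $Q=[-N,N]^4$. By
\eqref{Eq: bounds},
\begin{equation}\label{Eq: secant}
\|Dg-Df_N\|\le C/N
\end{equation}
on the interior of each $4$-simplex. Thus
$\Lip(g\circ f_N^{-1}-\id)\le C/N$, and $g$ is a homeomorphism.

Define $\hat g(y,s)=(s\,g(y/s),s)$ for $s>0$, and $\hat g=\id$ for
$s\le0$. Let $\Sigma$ be the rational fan in $\RR^5$ cut out by the
hyperplanes $s=0$, $y_i=ls$ and $y_i-y_j=ls$, with $l\in\ZZ$ and
$|l|\le2N+2$. It contains the cones over all simplices of $\shK$ in
$[-N-1,N+1]^4$, and $\hat g\in\PL_5$ is linear on its cones.

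It is convenient to describe atlases on the slice $s=1$. For a simplex
$\sigma\in\shK$ let $H_\sigma$ be its affine span and $U_\sigma$ its
open star. Let $A_\sigma$ be the group generated by the translations
along $H_\sigma$ and the dilations with centre on $H_\sigma$. For
$\sigma\subseteq\tau$ put $W_{\sigma,\tau}=A_\sigma\cdot U_\tau$. Let
$\shC_\sigma$ be the vector space of Lipschitz maps $u:\RR^4\to\RR^4$
with
\[
u(\alpha y)=r\,u(y)\qquad
\text{for all }\alpha\in A_\sigma\text{ with dilation factor }r.
\]
Such maps vanish on $H_\sigma$, and $\shC_\tau\subseteq\shC_\sigma$ for
$\sigma\subseteq\tau$. If $u\in\shC_\sigma$ and $\Lip(u)<1$, then
$\id+u$ is the restriction to $s=1$ of the map
\begin{equation}\label{Eq: homogenization}
(y,s)\longmapsto\big(y+u(y+(1-s)e),\,s\big),\qquad e\in H_\sigma,
\end{equation}
which lies in the group $\shG$ of the cone over $\sigma$.

The tangent map $g_\sigma$ is obtained by extending the affine pieces of
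$g$ around $\sigma$ to their tangent wedges along $\sigma$. Let
$a_\sigma$ be one of these affine pieces and write
\[
a_\sigma^{-1}\circ g_\sigma=\id+u^g_\sigma,\qquad
u_\sigma^g\in\shC_\sigma.
\]
The maps $\id+u^g_\sigma$, restricted to $U_\sigma$, are charts for the
pull-back by $g$ of the standard structure. By \eqref{Eq: bounds} and
\eqref{Eq: secant}, the linear parts of $g$ on the $4$-simplices
containing $\sigma$ differ by at most $C/N$. Hence
\begin{equation}\label{Eq: small charts}
\Lip(u^g_\sigma)\le C/N,\qquad\text{and}\qquad
u_\sigma^g=0\ \text{ if }\sigma\not\subseteq Q.
\end{equation}

\subsection{A path with small charts}

To compute $\theta(\hat g)$ we need a path from $\fos_0$ to
$\hat g^*\fos_0$ whose transport we can control. We obtain it by
averaging charts.

\begin{lemma}\label{Lem: small path}
There are $u_{\sigma,t}\in\shC_\sigma$, for $\sigma\in\shK$ and
$t\in\RR$, jointly continuous in $t$ and $y$, with the following
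properties.
\begin{enumerate}
\item
$\Lip(u_{\sigma,t})\le C/N$, and $u_{\sigma,t}=0$ if
$\sigma\not\subseteq Q$.
\item
$u_{\sigma,t}=0$ for $t\le0$, and $u_{\sigma,t}=u_\sigma^g$ for
$t\ge4-\dim\sigma$.
\item
Put $\Phi_{\sigma,t}=\id+u_{\sigma,t}$. The maps
$(t,y)\mapsto(t,\Phi_{\sigma,t}(y))$ on $\RR\times U_\sigma$ are
smoothly compatible charts.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on $k=4-\dim\sigma$. For $k=0$ we have $\shC_\sigma=0$.
Let $k\ge1$, and let $\delta$ be the distance to $H_\sigma$. As in the
proof of Proposition~\ref{Prop: extension}, the charts already
constructed define a smooth structure on
\[
E=\RR\times(\RR^4\setminus H_\sigma).
\]

In the rest of the proof $\tau$ runs over the simplices containing
$\sigma$ as a facet. Choose a partition of unity $\rho_\tau$ on
$\RR^4\setminus H_\sigma$ that is subordinate to the $W_{\sigma,\tau}$,
invariant under $A_\sigma$ and smooth for the standard structure. We
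make these choices periodically in $\sigma$ and independently of $N$.
The quotient $(\RR^4\setminus H_\sigma)/A_\sigma$ is compact, and there
are only finitely many simplices up to translation. Hence
$\|D\rho_\tau\|\le C/\delta$. For the same reason there is $c>0$,
independent of $N$, such that the ball of radius $c\,\delta(y)$ about
any $y$ in the support of $\rho_\tau$ lies in $W_{\sigma,\tau}$.

Since $u_{\tau,t}$ vanishes on $H_\sigma$, we have
\begin{equation}\label{Eq: displacement}
|u_{\tau,t}|\le C\delta/N.
\end{equation}
For large $N$ the function $(t,y)\mapsto\rho_\tau(\Phi_{\tau,t}(y))$ on
$E$ therefore has its support in $\RR\times W_{\sigma,\tau}$. There it
is a smooth function of a chart, so it is smooth on all of $E$. It
differs from $\rho_\tau$ by at most $C/N$, so the sum of these functions
is at least $1/2$. Put
\[
w_{\tau,t}=\frac{\rho_\tau\circ\Phi_{\tau,t}}
{\sum_{\tau'}\rho_{\tau'}\circ\Phi_{\tau',t}},\qquad
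\bar u_t=\sum_\tau w_{\tau,t}\,u_{\tau,t},
\]
and extend $\bar u_t$ by zero on $H_\sigma$. The weights are
$A_\sigma$-invariant and locally Lipschitz in $y$, with
$\|Dw_{\tau,t}\|\le C/\delta$ almost everywhere. Together with
\eqref{Eq: displacement} this shows that $\bar u_t\in\shC_\sigma$ and
$\Lip(\bar u_t)\le C/N$. Moreover,
\[
\id+\bar u_t=\sum_\tau w_{\tau,t}\,\Phi_{\tau,t}
\]
is a smooth map $E\to\RR^4$.

Choose a smooth function $\chi:\RR\to[0,1]$ with $\chi(t)=0$ for
$t\le k-\frac12$ and $\chi(t)=1$ for $t\ge k$. Define
\[
u_{\sigma,t}=(1-\chi(t))\,\bar u_t+\chi(t)\,u_\sigma^g.
\]
Properties (1) and (2) follow from the induction hypothesis and
\eqref{Eq: small charts}. For $t>k-1$ the smooth structure of $E$ is the
product structure defined by the charts $\id+u^g_\tau$, and
$\id+u^g_\sigma$ is smooth for this structure. Hence
$(t,y)\mapsto\Phi_{\sigma,t}(y)$ is smooth on $E$. Its expression in any
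of the charts of $E$ is bi-Lipschitz for fixed $t$, so its differential
in $y$ is invertible. This proves (3).
\end{proof}

\begin{proposition}\label{Prop: secant}
For large $N$, $\theta(\hat g)$ is the class of $f$.
\end{proposition}

\begin{proof}
To the cone over a simplex $\sigma\subseteq Q$ assign the homogenization
\eqref{Eq: homogenization} of $\Phi_{\sigma,t}$. To every other non-zero
cone of $\Sigma$ assign the identity. By Lemma~\ref{Lem: small path}
this is a $\Sigma$-atlas over $\RR$, and it defines a path from $\fos_0$
to $\hat g^*\fos_0$.

We trivialize its sphere bundle by averaging once more. Let $\rho_v$,
$v\in\ZZ^4$, be a periodic smooth partition of unity on $\RR^4$, with
$\rho_v$ compactly supported in the open star of the vertex $v$. Put
\[
w_{v,t}=\frac{\rho_v\circ\Phi_{v,t}}
{\sum_{v'}\rho_{v'}\circ\Phi_{v',t}},\qquad
\Psi_t=\sum_vw_{v,t}\,\Phi_{v,t}.
\]
On the star of $v$ we have $|u_{v,t}|\le C/N$. As before, for large $N$
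the weights are well-defined, smooth for the structure of the path, and
have Lipschitz constant at most $C$ in $y$. It follows that
\begin{equation}\label{Eq: Psi}
|\Psi_t-\id|\le C/N,\qquad\Lip(\Psi_t-\id)\le C/N.
\end{equation}
Thus $(t,y)\mapsto(t,\Psi_t(y))$ is a smooth bijection onto the standard
$\RR\times\RR^4$, bi-Lipschitz in each chart for fixed $t$. It is
therefore a diffeomorphism. It is the identity outside $[-N-1,N+1]^4$,
so it extends to a trivialization of the sphere bundle. Since
$\Psi_t=\id$ for $t\le0$ and $\Psi_t=\Psi_4$ for $t\ge4$, the transport
is the class of $\Psi_4^{-1}$.

Hence $\theta(\hat g)$ is represented by $F=g\circ\Psi_4^{-1}$, a
compactly supported diffeomorphism of the standard $\RR^4$. By
\eqref{Eq: bounds}, \eqref{Eq: secant}, \eqref{Eq: Psi} and the chain
rule for bi-Lipschitz maps,
\[
\|DF-Df_N\|\le C/N
\]
almost everywhere, and thus everywhere. For large $N$ the maps
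$(1-\lambda)F+\lambda f_N$, $\lambda\in[0,1]$, are therefore local
diffeomorphisms of $\RR^4$. They are the identity outside a fixed
compact set, so they are proper, and hence are diffeomorphisms. They
form an isotopy from $F$ to $f_N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm: surjective}]
By Proposition~\ref{Prop: unimodular}, $\hat g$ is joined by linear
isotopies to an element of $G_5$. By Propositions~\ref{Prop: theta}
and~\ref{Prop: secant}, $\theta$ maps this element to the class of $f$.
\end{proof}

%===========================================================
\section{Higher dimensions and the Main Theorem}
\label{Sect: Higher}

\subsection{Normal derivatives}

For $n\ge6$ the proof of Proposition~\ref{Prop: extension} no longer
applies, because $S^4$ occurs as a normal sphere. We instead reduce to
$n=5$.

\begin{construction}\label{Constr: normal derivative}
\emph{(Normal derivatives.)}
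For each primitive $v\in\ZZ^n$ fix an isomorphism
$\ZZ^n/\ZZ v\simeq\ZZ^{n-1}$, taking the obvious one for the last basis
vector $e_n$. Let $g\in G_n$. Then $g(v)$ is primitive, and
$D_vg(x+rv)=D_vg(x)+rg(v)$ for $r\in\RR$. Thus $D_vg$ induces a map
$\RR^n/\RR v\to\RR^n/\RR g(v)$, which we view as an element
$\partial_vg\in G_{n-1}$. From \eqref{Eq: chain rule} and the definition
we obtain
\begin{equation}\label{Eq: cocycle}
\partial_v(g\circ g')=\partial_{g'(v)}g\circ\partial_vg',\qquad
\partial_{e_n}(h\times\id_\RR)=h\quad\text{for }h\in G_{n-1}.
\end{equation}
\end{construction}

\begin{lemma}\label{Lem: descent}
\begin{enumerate}
\item
If $g\in T_n$ then $\partial_vg\in T_{n-1}$ for all primitive $v$.
\item
For each $g\in G_n$ the elements $\partial_vg$ lie in finitely many
double cosets of $T_{n-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1)\ By \eqref{Eq: cocycle} it suffices to treat the generators. The
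case of a linear map is clear. Let $g$ be the mutation
\eqref{Eq: mutation} and write $v=(v',v_n)$. If $v'=0$ then
$\partial_vg$ is linear.

Otherwise $D_vg$ is the mutation given by the tangent function $D_{v'}h$
of $h$ at $v'$. Let $\ell$ be an integral linear function that agrees
with $h$ on a maximal cone containing $v'$, and put $h'=D_{v'}h-\ell$.
As a function on $\RR^n$, $h'$ is invariant under translation along $v$
and along $e_n$. Up to a factor in $\GL_n(\ZZ)$, the map $D_vg$ is
$x\mapsto x+h'(x)e_n$. Write the image of $e_n$ in $\ZZ^n/\ZZ v$ as
$qe$, with $e$ primitive and $q\in\ZZ$. The induced map on
$\RR^n/\RR v$ is $x\mapsto x+qh'(x)e$. This is a mutation in any lattice
basis ending with $e$.\\[1ex]
(2)\ Let $g$ be linear on the cones of the rational fan $\Sigma$, and
let $\sigma\in\Sigma$ have dimension $d\ge1$. Choose lattice coordinates
on source and target in which $L_\sigma$ and $L_{g\sigma}$ both equal
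$\RR^d\times\{0\}$ and $g_\sigma$ is the identity on this subspace. By
\eqref{Eq: tangent map},
\[
g_\sigma(x,y)=\big(x+\eta(y),\,g^\sigma(y)\big),\qquad
x\in\RR^d,\ y\in\RR^{n-d},
\]
with $g^\sigma\in G_{n-d}$ and $\eta$ integral piecewise linear. For
primitive $v\in\Int\sigma$, the induced map modulo $v$ has the same form
with $x\in\RR^{d-1}$ and with the same $g^\sigma$. A map
$(x,y)\mapsto(x+\eta(y),y)$ is a product of mutations up to permutation
of the coordinates. Hence
\[
\partial_vg\in T_{n-1}\cdot(\id_{\RR^{d-1}}\times g^\sigma)\cdot T_{n-1}.
\]
There are only finitely many $\sigma$.
\end{proof}

\subsection{Proof of Theorem~\ref{Thm: Main}}

(a)\ This is Proposition~\ref{Prop: theta} together with
Theorem~\ref{Thm: surjective}.\\[1ex]
(b)\ By (a) there is $g\in G_5$ such that $\theta(g)$ is the class of
the diffeomorphism of Theorem~\ref{Thm: KPT}. This class is non-trivial
and orientation preserving, so $g\notin T_5$ by
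Proposition~\ref{Prop: theta}. By \eqref{Eq: cocycle} and
Lemma~\ref{Lem: descent},1, if $h\times\id_\RR$ is tame then so is $h$.
Hence $g_n=g\times\id_{\RR^{n-5}}$ is wild for all $n\ge5$.

Now let $n\ge6$. For $h\in G_n$ let $Z(h)$ be the set of primitive $v$
with $\partial_vh\notin T_{n-1}$. It is contained in a finite union of
hyperplanes, since $\partial_vh$ is linear for $v$ in the interior of a
maximal cone. By \eqref{Eq: cocycle} and Lemma~\ref{Lem: descent},1 the
set $Z(h)$ depends only on the coset $T_nh$, and
$Z(ha)=a^{-1}Z(h)$ for $a\in\GL_n(\ZZ)$. We have $e_n\in Z(g_n)$, and
$\GL_n(\ZZ)$ acts transitively on primitive vectors. Thus the sets
$Z(h)$ cover all primitive vectors. Finitely many hyperplanes do not, so
there are infinitely many cosets.\\[1ex]
(c)\ Suppose $G_n$ is generated by $T_n$ and a finite symmetric set
$\Gamma$. For $h\in G_{n-1}$ write $h\times\id_\RR$ as a word in these
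generators and apply $\partial_{e_n}$. By \eqref{Eq: cocycle} and
Lemma~\ref{Lem: descent},1, $h$ is a product of elements of $T_{n-1}$
and of elements $\partial_v\gamma$ with $\gamma\in\Gamma$. By
Lemma~\ref{Lem: descent},2, $G_{n-1}$ is therefore generated by
$T_{n-1}$ and finitely many elements. By induction the same holds for
$G_5$ and $T_5$. Since $\theta$ is surjective and $\theta(T_5)$ is
finite, $\pi_0\Diff(S^4)$ is finitely generated.
\qed

\subsection{Toric pairs}

Call a birational self-map of $(\CC^\times)^n$ \emph{elementary} if it
is a monomial automorphism, a translation, or of the form
\[
(x',x_n)\longmapsto(x',x_nF(x')),\qquad
F\in\CC(x_1,\dots,x_{n-1})^\times.
\]

\begin{corollary}\label{Cor: toric}
For each $n\ge5$ there are smooth projective toric $n$-folds $X$, $X'$
and a combinatorial isomorphism of their fans with the following
property. No composition $\varphi:X\dashrightarrow X'$ of elementary
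maps is a local isomorphism at every torus fixed point that matches the
toric divisors through that point as prescribed.
\end{corollary}

\begin{proof}
Let $g\in G_n$ be wild. Choose a projective fan $\Sigma'$ on whose cones
$g^{-1}$ is linear, and a unimodular projective refinement $\Sigma$ of
$g^{-1}\Sigma'$. Then $g\Sigma$ is unimodular. It is also projective: if
$\psi$ and $\psi'$ are strictly convex support functions for $\Sigma$
and $\Sigma'$, then $\psi\circ g^{-1}+R\psi'$ is one for $g\Sigma$ when
$R\gg0$. Let $X$ and $X'$ be the toric varieties of $\Sigma$ and
$g\Sigma$, with the fans identified by $g$.

For $v\in\RR^n$ let $\nu_v$ be the monomial valuation
$\sum c_mx^m\mapsto\min\{\langle m,v\rangle\,|\,c_m\neq0\}$. Expanding
in powers of $x_n$ shows that the displayed elementary map carries
$\nu_{(v',v_n)}$ to $\nu_{(v',\,v_n+\nu_{v'}(F))}$. Thus every
composition of elementary maps acts on the monomial valuations by an
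element of $T_n$. On the other hand, a map $\varphi$ as in the statement
pulls back the toric coordinates at each fixed point to the
corresponding toric coordinates times units. It therefore carries
$\nu_v$ to $\nu_{g(v)}$ for all $v$. This contradicts $g\notin T_n$.
\end{proof}

\begin{remark}
Over a valued field one considers homeomorphisms of $\RR^n$ with
finitely many affine pieces, whose linear parts lie in $\GL_n(\ZZ)$ and
whose translation parts are arbitrary. The tame ones are generated by
the affine maps of this kind and by the maps \eqref{Eq: mutation} with
$h$ any tropical rational function. Sending $g$ to
$x\mapsto\lim_{R\to\infty}g(Rx)/R$ is a homomorphism that retracts this
larger group onto $G_n$ and takes its tame generators into $T_n$. The
elements of Theorem~\ref{Thm: Main},(b) therefore remain wild in the
larger group.
\end{remark}

%===========================================================
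\end{document}
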